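\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\BM}{\mathbf{M}}
\newcommand{\BN}{\mathbf{N}}
\newcommand{\FM}{\mathfrak{M}}
\newcommand{\hFM}{\widehat{\mathfrak{M}}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bX}{\overline{X}}
\newcommand{\eps}{\varepsilon}
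\newcommand{\ii}{\sqrt{-1}}
\newcommand{\git}{/\!\!/}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Vol}{\operatorname{Vol}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Quiver varieties and Ricci-flat metrics on Hilbert schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Nakajima's quiver varieties, with their quotient metrics, are the local models of Yau's Ricci-flat metrics on Hilbert schemes of K3 surfaces and on their deformations. More precisely, let $X\to\bX$ be any birational contraction of a projective manifold of $K3^{[n]}$-type onto a projective variety. On a neighbourhood of fixed size of each fibre, the hyperk\"ahler metrics with periods close to those of $\bX$ are $(1+\eps)$-bi-Lipschitz to a quiver variety, and the moment map parameter is a linear function of the three periods. The singularities of $\bX$ need not be isolated or of quotient type, and the complex structure and the K\"ahler class may degenerate together at arbitrary rates. It follows that every bubble of such a degeneration is a quiver variety.
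\end{abstract}

\maketitle

\section{Introduction}

The hyperk\"ahler metric of a quiver variety $\FM_\zeta$ is explicit: it is a quotient of a flat metric \cite{Na1}. The hyperk\"ahler metrics of compact manifolds are known only through Yau's existence theorem. In complex dimension two these two kinds of metrics are closely related. If Ricci-flat metrics on a K3 surface degenerate without collapsing, then the limit has singularities $\C^2/\Gamma$, and the regions which shrink are modelled on Kronheimer's ALE spaces $X_\Gamma$ (see \cite{An,BKN,Ko,Kr}).

In higher dimensions the corresponding statements about complex structures are known. Kuznetsov \cite{Ku} identified the Hilbert schemes of points on $X_\Gamma$ with quiver varieties, and Arbarello and Sacc\`a \cite{AS1,AS2} did the same for the singularities of moduli spaces of sheaves on K3 surfaces. So one may ask whether quiver varieties also describe the \emph{metrics} on these compact manifolds. The main result of this paper is that they do.

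Let $X$ be a projective manifold of $K3^{[n]}$-type, let $\pi:X\to\bX$ be the contraction given by a nef and big line bundle $L$, and let $F$ be a fibre of $\pi$. Consider a small deformation $(X_s,\sigma_s)$ of $X$ with its symplectic form, and a K\"ahler class $\kappa$ on $X_s$ close to $c_1(L)$. Changing the resolution of $\bX$ and the marking, we may assume that $\kappa$ is nonnegative on the curves contracted by $\pi$. We identify $X_s$ near $F$ with an open subset of a quiver variety $\FM_\zeta$, where
$$
\zeta=\big(j[\sigma_s],\,j\kappa\big)
$$
for a fixed linear map $j$, and we prove that Yau's metric $\omega_{s,\kappa}$ and Nakajima's metric $\omega_\zeta$ satisfy
$$
(1-\eps)\,\omega_\zeta\le\omega_{s,\kappa}\le(1+\eps)\,\omega_\zeta
$$
(Theorems~\ref{main} and~\ref{k3}). The neighbourhood of $F$ on which this holds depends on $\eps$ but not on $(s,\kappa)$. Thus the estimate describes the metric at all scales at once, however close $\zeta$ is to the walls. We do not treat collapsing sequences or non-projective limits.

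The earlier results concern either the models or the singular limit. Joyce \cite{J} constructed quasi-ALE metrics on resolutions of non-isolated quotient singularities, Carron \cite{Ca} identified one of them with Nakajima's metric on the Hilbert scheme of the plane, and Dimakis and Rochon \cite{DR} described many quiver varieties at infinity. The tangent cones of the singular metric on $\bX$ are governed by the theory of Donaldson and Sun \cite{DS2}; see \cite{NO} for the symplectic case. The convergence of a singular metric to its tangent cone was proved by Hein and Sun \cite{HS} for a class of isolated singularities, and by Chiu and Sz\'ekelyhidi \cite{CS}, on the level of potentials, for non-isolated ones. For the problem of finding the bubbles of the nearby smooth metrics from algebraic data see \cite{dBS,Su}.

We use the main theorem of \cite{CS} as an input. The iteration in section~3 also follows the scheme of \cite{CS} and \cite{Sa}. The new points are that quiver varieties are closed under taking slices, which lets us run the iteration uniformly in $\zeta$ and down to the smallest scale, and that the linearized hyperk\"ahler equation can be solved in terms of invariant polynomials.

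In section~2 we collect the properties of quiver varieties which we need and compare their metrics with those of their slices. In section~3 we prove that a hyperk\"ahler metric whose potential is close to that of $\omega_\zeta$ is itself close to $\omega_\zeta$, uniformly in $\zeta$. In section~4 we prove the main theorems. In section~5 we deduce that all rescaled limits are quiver varieties, and that the curvature blows up as the reciprocal of a period.

\section{Quiver varieties}

We write $dd^c=\frac{\ii}{2}\partial\bar\partial$. Hyperk\"ahler structures are written as pairs $(\omega,\sigma)=(\omega_1,\omega_2+\ii\omega_3)$, with complex structures $I_1,I_2,I_3$. The word ``holomorphic'' refers to $I_1$. We pass to subsequences without mention when this is harmless.

\subsection*{Definition}

Let $Q$ be a finite quiver, possibly with loops, and let $\alpha$ be a dimension vector. The space $\BM$ of $\alpha$-dimensional representations of the double of $Q$ is a flat hyperk\"ahler manifold with K\"ahler form $dd^c|B|^2$. It is acted on by $K=\prod U(\alpha_j)/U(1)$ and by its complexification $G$. A \emph{datum} is a finite product of such pairs $(K,\BM)$. Statements about $\alpha$ are understood factor by factor.

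Let $\mu=(\mu_\C,\mu_\R)$ be the moment map and put $Z=(\fk^*)^K$. For $\zeta=(\zeta_\C,\zeta_\R)\in Z_\C\oplus Z$ the quiver variety is
$$
\FM_\zeta=\mu^{-1}(\zeta)/K\subset\BM/K .
$$
Convergence of points of different $\FM_\zeta$ is understood in $\BM/K$. We call $\zeta$ \emph{free} if $K$ acts freely on $\mu^{-1}(\zeta)$. Then $(\FM_\zeta,\omega_\zeta,\sigma_\zeta)$ is a complete hyperk\"ahler manifold of complex dimension $m=\dim_\C\BM-2\dim K$. In general $\FM_\zeta$ is the quotient of the $\zeta_\R$-semistable part of $\mu_\C^{-1}(\zeta_\C)$ by $G$ (see \cite{Ki}), and its open orbit type stratum $\FM_\zeta^\circ$ is a hyperk\"ahler manifold.

We put $r=|B|$ and $\FM_\zeta(t)=\{r<t\}$. The function $r$ is $1$-Lipschitz. The dilation $D_t:B\mapsto tB$ identifies $(\FM_\zeta,t^2\omega_\zeta,t^2\sigma_\zeta)$ with $\FM_{t^2\zeta}$. We write $B=(z,B')$ according to the orthogonal decomposition $\BM=\BM^K\oplus\BM'$. Thus $\FM_\zeta=\BM^K\times\FM'_\zeta$, and we put $m'=m-\dim_\C\BM^K$. Finally, we write $Y=\FM_0$.

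If $(0,\theta)$ is free, then the varieties $\FM_{(\zeta_\C,\theta)}$ form a smooth family $\CM_\theta\to Z_\C$, which is projective over $\BM\git G$. Its fibre over $0\in\BM\git G$ is called the \emph{core}.

The map $B\mapsto(\mu_\R(B),[B])\in\fk^*\times\BM\git G$ is homogeneous and vanishes only at the origin. So it is proper, and
\begin{equation}\label{proper}
|B|^2\le C\big(|\mu_\R(B)|+\bar r(B)^2\big),\qquad\text{where }\ \bar r(B)=\inf_{g\in G}|gB| .
\end{equation}
In particular, if $\mu_\R(B_i)\to0$ and $[B_i]$ converges, then $B_i$ converges modulo $K$ to the shortest vector over the limit.

\subsection*{Roots and free parameters}

After a rotation of $I_1,I_2,I_3$ we may assume that every $\beta\le\alpha$ orthogonal to $\zeta_\C$ is also orthogonal to $\zeta_\R$. Then $\FM_\zeta=\mu_\C^{-1}(\zeta_\C)\git G$, and the results of Crawley-Boevey \cite{CB1,CB2,CB3} apply. The variety $\FM_\zeta$ is nonempty if and only if $\alpha$ is a sum of positive roots $\beta_j$ orthogonal to $\zeta$. In this case it is irreducible and normal. The parameter $\zeta$ is not free if and only if there is such a sum with at least two terms. Points with trivial stabilizer exist if and only if $\alpha\in\Sigma_\zeta$. This means that $\alpha$ is a root and $p(\alpha)>\sum p(\beta_j)$ for all such sums with at least two terms, where $p(\alpha)=1-\frac12(\alpha,\alpha)$.

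\begin{lemma}\label{small}
Let $\zeta_i\to0$. If the sets $\mu^{-1}(\zeta_i)$ are nonempty, they contain points tending to $0$. If the $\zeta_i$ are not free, these points can be chosen with nontrivial stabilizers.
\end{lemma}

\begin{proof}
Taking direct sums, we reduce both statements to the first one for an indivisible root $\alpha$. We may assume that all $\zeta_{\R,i}$ lie in the closure of one chamber of the arrangement of hyperplanes $\beta^\perp$, $0<\beta<\alpha$. Take $\theta$ in this chamber. Since $\CM_\theta\to Z_\C$ is smooth, it has points over $\zeta_{\C,i}$ tending to a point of the core. They are $\zeta_{\R,i}$-semistable, so the closures of the corresponding orbits meet $\mu^{-1}(\zeta_i)$. Now apply \eqref{proper}.
\end{proof}

\subsection*{Potentials}

For $\xi\in Z$ let $\ell_\xi:G\to\R$ be the homomorphism such that $g\mapsto|gB|^2-\ell_\xi(g)$ is critical at $g=1$ exactly when $\mu_\R(B)=\xi$. It is linear in $\xi$. Put
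$$
\Phi_\xi(B)=\inf_{g\in G}\big(|gB|^2-\ell_\xi(g)\big).
$$
For free $\zeta$ the pullback of $\omega_\zeta$ to the stable part of $\mu_\C^{-1}(\zeta_\C)$ is $dd^c\Phi_{\zeta_\R}$ (see \cite{HKLR}). We need three consequences.

First, the group $Sp(\BM)^G$ acts on each $\FM_\zeta$ and preserves $\sigma_\zeta$. By \eqref{proper} we have $r(gx)\le C_1r(x)$ for all $g$ near $1$, with $C_1\ge1$ independent of $\zeta$. Let $\fp$ be the space of hermitian elements in the Lie algebra of this group, and put $h_P=\langle PB,B\rangle$ for $P\in\fp$. Differentiating $\Phi_{\zeta_\R}(e^{tP}B)$ in $t$ we get
\begin{equation}\label{flavour}
(e^P)^*\omega_\zeta=\omega_\zeta+dd^cb_P,\qquad b_P(x)=2\int_0^1h_P(e^{tP}x)\,dt .
\end{equation}

Second, let $t\ge1$. The varieties $\FM'_\zeta$ and $\FM'_{(\zeta_\C,\zeta_\R/t)}$ coincide as holomorphic symplectic manifolds. So the function $b^t=t\Phi_{\zeta_\R/t}-\Phi_{\zeta_\R}$ on $\FM'_\zeta$ satisfies
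\begin{equation}\label{stretch}
\omega_\zeta+dd^cb^t>0,\qquad(\omega_\zeta+dd^cb^t)^{m'}=t^{m'}\omega_\zeta^{m'},\qquad0\le b^t\le(t-1)|B'|^2 .
\end{equation}

Third, let $(0,\theta)$ be free. Write a $\theta$-stable point as $B=gB_\theta$ with $\mu_\R(B_\theta)=\theta$, and put $\tau_\xi(B)=\ell_\xi(g)$. Then $\gamma_\xi=dd^c\tau_\xi$ descends to a smooth form on $\CM_\theta$, which is linear in $\xi$. We denote its class by $\cl(\xi)$ and call such classes \emph{tautological}. The function $\rho_\xi=\Phi_\xi-\tau_\xi$ also descends. If $\zeta$ is free and $\FM_\zeta$ is a fibre of $\CM_\theta$, then
$$
\omega_\zeta=\gamma_{\zeta_\R}+dd^c\rho_{\zeta_\R}.
$$
The class of $\sigma_\zeta$ is $\cl(\zeta_\C)$, by the Duistermaat--Heckman formula.

Let $\mathbf C_\theta$ be the set of $\xi$ for which all points of $\FM_{(0,\theta)}$ are $\xi$-semistable. It is a closed rational polyhedral cone. For $\xi\in\mathbf C_\theta$ all points of $\CM_\theta$ are $\xi$-semistable, because the unstable locus is closed and invariant under dilations.

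\begin{lemma}\label{rho}
As $\xi\to0$ in $\mathbf C_\theta$, we have $\rho_\xi\to\bar r^2$ locally uniformly on $\CM_\theta$.
\end{lemma}

\begin{proof}
The function $\rho_0=\bar r^2$ is continuous, and the upper bound follows by testing the infimum on a fixed $g$. Let $\xi_j$ be rational generators of $\mathbf C_\theta$. For any stable $B$ there is a semi-invariant $f$ with $f(B)\ne0$ and $|f(gB)|=e^{c\ell_{\xi_j}(g)}|f(B)|$, where $c>0$. Since $f$ is a polynomial, $\rho_{\xi_j}$ is bounded below near $B$. Write $\xi=\sum t_j\xi_j$ with $t_j\ge0$ tending to $0$. As $\rho_\xi$ is concave in $\xi$, we have $\rho_\xi\ge(1-\sum t_j)\rho_0+\sum t_j\rho_{\xi_j}$.
\end{proof}

\subsection*{Slices}

Let $B\in\mu^{-1}(\zeta)$ have stabilizer $H\subset K$, and let $\BN$ be the orthogonal complement of the quaternionic span of $\fk B$. Then $(H,\BN)$ is again a datum, called the \emph{slice} at $B$. We mark the objects attached to it by a hat. The germ of $\FM_\zeta$ at $B$, with its stratification, is isomorphic to the germ of $\hFM_0$ at $0$ (see \cite{Na1,CB3,Ma}). We need a metric version of this fact.

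\begin{lemma}\label{slice}
Let $\zeta_i\to\zeta$ be free and put $\hat\zeta_i=\zeta_i|_\fh$. For large $i$ the parameter $\hat\zeta_i$ is free, and there are holomorphic symplectic open embeddings $\Psi_i:\hFM_{\hat\zeta_i}(\delta_0)\to\FM_{\zeta_i}$, with $\delta_0$ independent of $i$, which have the following properties. A sequence $x_i\in\FM_{\zeta_i}$ tends to $B$ if and only if eventually $x_i=\Psi_i(\hat x_i)$ with $r(\hat x_i)\to0$. Moreover,
$$
\Psi_i^*\omega_{\zeta_i}=\hat\omega_{\hat\zeta_i}+dd^cv_i,\qquad\limsup_{i\to\infty}\ \sup_{r<\delta}|v_i|\le C\delta^3\quad\text{for all }\delta\le\delta_0 .
$$
\end{lemma}

\begin{proof}
Write $\fk=\fh\oplus\fm$, and note that $\zeta|_\fh=0$. The holomorphic form of the Guillemin--Sternberg--Marle theorem (see \cite{Ma}) gives an $H$-equivariant holomorphic germ $s:(\fm_\C^*\oplus\BN,0)\to(\BM,B)$, transversal to the $G$-orbit, such that $ds|_\BN$ is the inclusion, each $s(\nu,\cdot)$ is symplectic, and
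$$
\mu_\C(s(\nu,n))=\zeta_\C+\nu+\hat\mu_\C(n).
$$
The map $(k,a,\nu,n)\mapsto ke^{\ii a}s(\nu,n)$ identifies a neighbourhood of the zero section of $K\times_H(\fm\oplus\fm_\C^*\oplus\BN)$ with a neighbourhood of $KB$.

Let $\nu_i$ be the $\fm^*_\C$-component of $\zeta_{\C,i}-\zeta_\C$. It is $H$-invariant. For small $n$ put
$$
f_i(n)=\min_{a\in\fm\text{ small}}\Big(|e^{\ii a}s(\nu_i,n)|^2-\ell_{\zeta_{\R,i}}(e^{\ii a})\Big).
$$
The minimum is nondegenerate, so the $f_i$ are smooth $H$-invariant functions converging smoothly to a function $f$. As $\BN$ is orthogonal to the $G$-orbit, the minimizer in the definition of $f$ is $O(|n|^2)$. Hence $f=\Re q+|n|^2+O(|n|^3)$ for an $H$-invariant holomorphic polynomial $q$.

Call $n$ \emph{critical} for $f_i$ if $h\mapsto f_i(hn)-\ell_{\hat\zeta_{\R,i}}(h)$ is critical at $1\in H_\C$. The point $e^{\ii a}s(\nu,n)$ lies in $\mu^{-1}(\zeta_i)$ if and only if $\nu=\nu_i$, $\hat\mu_\C(n)=\hat\zeta_{\C,i}$, the element $a$ is the minimizer, and $n$ is critical. So near $B$ the variety $\FM_{\zeta_i}$ is the K\"ahler quotient of $\hat\mu_\C^{-1}(\hat\zeta_{\C,i})$ formed with the potential $f_i-\Re q$ in place of $|n|^2$.

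Cut off $f_i-\Re q-|n|^2$ outside a fixed small ball, and call the result $e_i$. If the ball is small enough, then $|n|^2+e_i$ is strictly plurisubharmonic on $\BN$ for large $i$, and $e=\lim e_i$ satisfies $|e|\le\frac12|n|^2$. Since $e_i$ is bounded, an $H_\C$-orbit contains a critical point $n$ for $|n|^2$ if and only if it contains a critical point $n'$ for $|n|^2+e_i$. Both are unique modulo $H$, and they coincide if one of them lies outside the ball.

As $i\to\infty$, the limits of bounded sequences of such pairs $n,n'$ lie in one fibre of $\BN\to\BN\git H_\C$. They minimize $|n|^2$ and $|n|^2+e$ on this fibre, so their norms differ by a factor at most $2$. We define $\Psi_i(n)=e^{\ii a}s(\nu_i,n')$, where $a$ is the minimizer. The difference $v_i$ of the two quotient potentials lies between $e_i(n')$ and $e_i(n)$, which gives the estimate. Finally, if $\hat\zeta_i$ were not free, Lemma~\ref{small} and this construction would give points of $\mu^{-1}(\zeta_i)$ with nontrivial stabilizers.
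\end{proof}

\subsection*{Admissible data}

We call a datum \emph{admissible} if $\alpha$ is an indivisible root and $\dim Y=m$.

\begin{lemma}\label{adm}
Assume that the datum is admissible.

\noindent$(i)$ All slices are admissible. If $(\zeta_\C,\zeta_\R+t\theta)$ is free for small $t>0$, then the natural map $\FM_{(\zeta_\C,\zeta_\R+t\theta)}\to\FM_\zeta$ is a resolution of singularities.

\noindent$(ii)$ Let $\zeta_i\to\zeta$ be free. Then $\FM_{\zeta_i}$ converges smoothly to $\FM_\zeta^\circ$ near each point of $\FM_\zeta^\circ$. For any $R,\eps>0$ there is a compact subset of $\FM_\zeta^\circ$ such that the part of $\FM_{\zeta_i}(R)$ outside any given neighbourhood of it has volume less than $\eps$ for large $i$.

\noindent$(iii)$ There is $c>0$ such that, for all free $\zeta$, every metric ball of radius $R$ in $\FM_\zeta$ has volume at least $cR^{2m}$.
\end{lemma}

\begin{proof}
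$(i)$ After a rotation, $\FM_\zeta$ is an affine variety whose asymptotic cone lies in $Y$. So $\dim\FM_\zeta\le m$. On the other hand, the image of any family $\CM_{\theta'}$ in $\BM\git G$ is closed and irreducible, and its general fibre over $Z_\C$ has dimension $m$. So all its fibres have dimension at least $m$. Hence the map in question is surjective and generically finite.

It follows that every point of $\FM_\zeta$ is a limit of points with free parameters. By Lemma~\ref{slice} every slice has a nonempty quiver variety with a free parameter, so its dimension vector is an indivisible root. Thus it is admissible. At a point of $\FM_\zeta^\circ$ we have $\hFM_0=\BN^H$, so every $\hFM_{\hat\zeta}$ is the product of $\BN^H$ and a point. Hence the map has degree one.

$(ii)$ At a point of $\FM_\zeta^\circ$, the potentials $v_i$ are functions on a ball in $\BN^H=\C^m$. They converge uniformly to $e|_{\BN^H}$, and $dd^c(|n|^2+e)|_{\BN^H}$ is the metric of $\FM_\zeta^\circ$. They solve the Monge--Amp\`ere equation with constant right hand side, so the convergence is smooth by Savin's small perturbation theorem (see \cite{Sa} and \cite[\S3]{CS}).

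For the second statement we may assume that all $\FM_{\zeta_i}$ are fibres of one family $\CM_\theta$. Their volume forms are determined by $\sigma$, so they vary smoothly in this family. It remains to note that $\CM_\theta\to\BM\git G$ is proper, and that the preimage of $\FM_\zeta\setminus\FM_\zeta^\circ$ in $\FM_{(\zeta_\C,\theta)}$ has measure zero.

$(iii)$ Fix $y\in Y^\circ$ and let $y_\zeta\in\FM_\zeta$ be a point nearest to $y$. Apply $(ii)$ along the segment from $D_{1/2}y$ to $y$. For all small free $\zeta$, the unit ball around $y_\zeta$ has volume bounded below, and the distance from $y_\zeta$ to $D_{1/2}y_{4\zeta}$ is bounded above. Now let $\zeta$ be any free parameter. The points $D_{2^k}y_{\zeta/4^k}$ of $\FM_\zeta$ lie within distance $C2^k+O(1)$ of a fixed point, and the balls of radius $2^k$ around them have volume at least $c\,2^{2mk}$. Here $c$ and $C$ do not depend on $\zeta$. The Bishop--Gromov inequality finishes the proof.
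\end{proof}

We call a datum \emph{reduced} if each of its factors is of one of two types:
\begin{itemize}
\item[(a)] $\alpha\in\Sigma_0$ is indivisible;
\item[(b)] $Q$ is an affine Dynkin quiver (or the quiver with one loop) with a new vertex joined to the extending one, and $\alpha=(1,n\bv^0)$, where $\bv^0$ is the minimal imaginary root and $n\ge2$.
\end{itemize}
Type (b) is the case studied in \cite{Ku}, where $Y=S^n(\C^2/\Gamma)$. Reduced data are admissible.

\begin{lemma}\label{red}
$(i)$ Every nonempty $\FM_{(0,\theta)}$ with $(0,\theta)$ free is isomorphic to such a variety for a reduced datum. The isomorphism preserves the core and the space of tautological classes.

\noindent$(ii)$ For a reduced datum, $Y^\circ$ is the smooth locus of $Y$. If $\zeta_i\to0$ are not free, then the $\FM_{\zeta_i}$ have singular points tending to $0$.
\end{lemma}

\begin{proof}
$(i)$ We may take $\theta$ general. The reflection functors \cite{Na2} are hyperk\"ahler isometries commuting with dilations, so they preserve the core and the span of the classes $[\omega_\zeta]$. If $\alpha$ is a real root, the variety is a point. Otherwise we may assume that $\alpha$ lies in the fundamental region. It is indivisible.

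If $\alpha\notin\Sigma_0$, then by \cite[Theorem~8.1]{CB1} its support consists of two parts joined by one edge. Either $\alpha$ equals $1$ at both ends of this edge, or the edge together with one of the parts is of type (b). Cutting a quiver at a vertex where $\alpha=1$ splits the datum into a product. So we conclude by induction on $\sum\alpha_j$.

$(ii)$ It suffices to consider one factor. If $\alpha\in\Sigma_\zeta$, then the points with trivial stabilizer are dense in $\FM_\zeta$, so every slice has $\hat\alpha\in\Sigma_0$. By Le Bruyn's theorem \cite{LB}, every point with nontrivial stabilizer is then singular. This applies to type (a) for all $\zeta$. It also applies to type (b) when $\zeta\cdot\bv^0\ne0$, because $p(1,\bv)=\bv_0-\frac12(\bv,\bv)<n$ for $\bv<n\bv^0$. In these cases we use Lemma~\ref{small}.

In the remaining case $\FM_\zeta$ is, after a rotation, the $n$-th symmetric power of the surface corresponding to $\bv^0$ (see \cite{CB2}). It is singular at every point $n\cdot y$, and we can take $y\to0$ by Lemma~\ref{small}. Being singular depends only on the slice, so it is not affected by the rotation. For $\zeta=0$ the smooth points of $S^n(\C^2/\Gamma)$ are the sets of $n$ distinct nonzero points, and they form $Y^\circ$.
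\end{proof}

\section{Stability of Nakajima's metrics}

Let $\zeta$ be free. A smooth function $u$ on an open subset of $\FM_\zeta$ is a \emph{hyperk\"ahler potential} if $(\omega_\zeta+dd^cu,\sigma_\zeta)$ is a hyperk\"ahler structure. The two metrics then have the same volume form. By the inequality of arithmetic and geometric means, $u$ is subharmonic for $\omega_\zeta$ and superharmonic for $\omega_\zeta+dd^cu$.

\begin{theorem}\label{stab}
Fix an admissible datum. For every $\eps>0$ there is $\eta>0$ with the following property. If $\zeta$ is any free parameter and $u$ is a hyperk\"ahler potential on $\FM_\zeta(1)$ with $|u|\le\eta$, then $|dd^cu|_{\omega_\zeta}\le\eps$ on $\FM_\zeta(1/2)$.
\end{theorem}

Note that $\eta$ does not depend on $\zeta$, although the curvature of $\omega_\zeta$ is in general unbounded as $\zeta$ varies.

\subsection*{The linearized equation}

Put $I_0=1$ and consider the equation
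\begin{equation}\label{lin}
\sum_{a=0}^3\nabla^2h(I_av,I_av')=0\qquad\text{for all tangent vectors }v,v'.
\end{equation}
It is the linearization of the condition that $u$ be a hyperk\"ahler potential. Indeed, if the metric is multiplied by $1+tk$ and $\sigma$ is fixed, then $I_2$ becomes $(1+tk)^{-1}I_2$. This has square $-1$ to first order exactly when $k$ anticommutes with $I_2$. For the variation $dd^ch$, the tensor $k$ is a multiple of the $I_1$-invariant part of $\nabla^2h$, and we get \eqref{lin}.

\begin{lemma}\label{taylor}
There is a constant $C_0$ with the following property. Let $h$ be a real solution of \eqref{lin} on $Y^\circ(1)$ with $|h|\le1$. Then there are a $G$-invariant polynomial $f$ and $P\in\fp$ with $|P|\le C_0$ such that
$$
|h-\Re f-2h_P|\le C_0r^3\qquad\text{on }Y^\circ(1/2).
$$
\end{lemma}

\begin{proof}
The group $\HH^*$ acts on $Y^\circ$ by homotheties which rotate $I_1,I_2,I_3$, so it preserves \eqref{lin}. The action is generated by the Euler field $E$ and by $E_a=I_aE$. We have $\nabla E=1$ and $\nabla E_a=I_a$. So for $r(y)=1$ the map $q\mapsto qy$ is a totally geodesic isometric immersion of $\HH\setminus0$, whose tangent spaces are quaternionic lines. By \eqref{lin}, $h(qy)$ is a bounded harmonic function on the punctured unit ball of $\HH$. It extends over the origin, and its Taylor expansion gives
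$$
h=\sum_{d\ge0}h_d,\qquad Eh_d=d\cdot h_d,\qquad|h_d|\le(d+1)^2r^d .
$$
Each $h_d$ is an average of $\HH^*$-translates of $h$, so it solves \eqref{lin}.

The $Sp(1)$-translates of $h_d$ span a finite-dimensional representation, which is a multiple of the irreducible one of dimension $d+1$. Let $\phi$ be a highest weight vector in it. Then $\phi(qy)$ is a holomorphic polynomial in $q$, that is, $E_1\phi=\ii\,d\cdot\phi$ and $E_3\phi=\ii E_2\phi$. Putting $v'=E$ in \eqref{lin} we get
$$
(d+2)\,v(\phi)+\sum_{a=1}^3(I_av)(E_a\phi)=0 .
$$
Let $v$ have type $(0,1)$, so that $I_1v=-\ii v$ and $I_3v=\ii I_2v$. The terms with $a=2,3$ cancel, and we obtain $(2d+2)v(\phi)=0$. So $\phi$ is holomorphic. It is homogeneous and locally bounded, and $Y$ is normal. Hence $\phi$ is the restriction of a $G$-invariant polynomial of degree $d$.

Thus $h_d$ is the restriction of a real $K$-invariant polynomial of degree $d$ which solves \eqref{lin} on $\BM$. For $d\le1$ this is the real part of a holomorphic invariant. For $d=2$ it is the sum of such a real part and a hermitian form $2\langle PB,B\rangle$, where $P$ commutes with $K$ and anticommutes with $I_2$. This means that $P\in\fp$. The bound on $P$ follows because these polynomials form a finite-dimensional space.
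\end{proof}

\subsection*{Proof of the Theorem}

We use induction on $\dim K$. If $m'=0$, then $\FM_\zeta$ is the flat space $\C^m$ and we apply Savin's theorem. So let $m'>0$. By compactness it suffices to prove the following statement.

\begin{itemize}
\item[$(*)$] \emph{Let $\zeta_i\to\zeta$ be free, and let $x_i\in\FM_{\zeta_i}$ tend to $B\in\mu^{-1}(\zeta)$. Let $u_i$ be hyperk\"ahler potentials on the intersections of $\FM_{\zeta_i}$ with a fixed neighbourhood of $B$, and let $\sup|u_i|\to0$. Then $|dd^cu_i|(x_i)\to0$.}
\end{itemize}

\begin{lemma}\label{off}
The statement $(*)$ holds if $B\notin\BM^K$.
\end{lemma}

\begin{proof}
The slice at $B$ is admissible and has a smaller group, so the Theorem holds for it. Given $\eps$, take the corresponding $\eta$. Both $v_i$ and $v_i+u_i\circ\Psi_i$ are hyperk\"ahler potentials on $\hFM_{\hat\zeta_i}(\delta)$. By Lemma~\ref{slice} they are bounded by $\eta\delta^2$ if $\delta$ is small and $i$ is large. After a dilation we see that both metrics are $\eps$-close to $\hat\omega_{\hat\zeta_i}$ at the point $x_i$.
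\end{proof}

\begin{lemma}\label{decay}
There are $\lambda\in(0,1)$ and $\eta_0>0$ with the following property. Let $\zeta$ be free with $|\zeta|\le\eta_0$, and let $u$ be a hyperk\"ahler potential on $\FM_\zeta(1)$ with $|u|\le\eta\le\eta_0$. Then there is $P\in\fp$ with $|P|\le C_0\eta$ such that on $\FM_\zeta(\lambda)$ we have
$$
(e^{-P})^*(\omega_\zeta+dd^cu)=\omega_\zeta+dd^cu',\qquad|u'|\le\tfrac12\lambda^2\eta .
$$
\end{lemma}

\begin{proof}
Choose $\lambda$ such that $8C_1\lambda<1$ and $A:=C_0(4\lambda)^3<\frac12\lambda^2$. Suppose that there are counterexamples $u_i$ with $\zeta_i\to0$ and $\eta_i\to0$.

By Lemma~\ref{adm} and Savin's theorem, $u_i\to0$ smoothly near each point of $Y^\circ(1)$. The Monge--Amp\`ere equation can be written as a linear elliptic equation for $u_i$, and its coefficients converge smoothly there. So $u_i/\eta_i$ converges smoothly to a function $h$ on $Y^\circ(1)$, which solves \eqref{lin}. Take $f$ and $P$ from Lemma~\ref{taylor} and put
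$$
u_i'=u_i\circ e^{-\eta_iP}+b_{-\eta_iP}-\eta_i\Re f,\qquad w_i=u_i'/\eta_i .
$$
By \eqref{flavour}, $u_i'$ is a potential of $\omega_i'=(e^{-\eta_iP})^*(\omega_{\zeta_i}+dd^cu_i)$. On $\FM_{\zeta_i}(4\lambda)$ we have $|w_i|\le\Lambda$ for some constant $\Lambda$. On $Y^\circ(4\lambda)$ the $w_i$ converge to $h-2h_P-\Re f$, which is bounded by $A$. We get a contradiction if we show that $\limsup\sup|w_i|\le A$ on the whole of $\FM_{\zeta_i}(\lambda)$.

By Lemma~\ref{adm}$(ii)$, the functions $(|w_i|-A)_+$ tend to zero in $L^2(\FM_{\zeta_i}(7\lambda/2))$. The function $(w_i-A)_+$ is subharmonic for the Ricci-flat metric $\omega_{\zeta_i}$. The mean value inequality \cite{LS} and Lemma~\ref{adm}$(iii)$ give
$$
w_i\le A+o(1)\qquad\text{on }\FM_{\zeta_i}(3\lambda).
$$
The function $(-w_i-A)_+$ is subharmonic for the Ricci-flat metric $\omega_i'$. By Lemma~\ref{off} this metric is uniformly close to $\omega_{\zeta_i}$ away from $\BM^K$. So for each fixed $\delta\in(0,\lambda)$ the same argument gives
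$$
w_i\ge-A-o(1)\qquad\text{on }\FM_{\zeta_i}(3\lambda)\cap\{|B'|\ge\delta\}.
$$

It remains to bound $w_i$ from below at a point $x\in\FM_{\zeta_i}(\lambda)$ with $|B'|<\delta$. Let $z_0$ be its component in $\BM^K$. On the compact set $\{|z-z_0|\le\lambda,\ |B'|\le\delta\}\subset\FM_{\zeta_i}(3\lambda)$ consider the function
$$
b=b^t-a|z-z_0|^2,\qquad a=\Lambda\eta_i/\lambda^2,\qquad t=(1-a)^{-(m-m')/m'} .
$$
By \eqref{stretch}, $\omega_{\zeta_i}+dd^cb$ is a K\"ahler form with the same volume form as $\omega_i'$. Hence $u_i'-b$ attains its minimum on the boundary. Where $|z-z_0|=\lambda$ we have $u_i'-b\ge-(t-1)\delta^2$. Where $|B'|=\delta$ we have $u_i'-b\ge-(A+o(1))\eta_i-(t-1)\delta^2$. Since $b(x)\ge0$ and $t-1=O(\eta_i)$, we get
$$
w_i(x)\ge-A-o(1)-C\delta^2 ,
$$
with $C$ independent of $\delta$. It remains to let $\delta\to0$.
\end{proof}

Now we prove $(*)$ for $B\in\BM^K$. In this case $\zeta=0$. After a translation and a fixed dilation we may assume that $x_i$ has $z=0$, that $r(x_i)\to0$, and that $|u_i|\le\eta_i\to0$ on $\FM_{\zeta_i}(1)$. Choose $r_0\le\lambda/2C_1$ so small that $|\mu|\le\eta_0$ on the ball of radius $r_0$ in $\BM$.

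Fix a large $i$. As long as the marked point $x$ satisfies $r(x)\le r_0$, we apply Lemma~\ref{decay} and then dilate by $\lambda^{-1}$. This replaces $x$ by $D_{1/\lambda}e^Px$, multiplies the parameter by $\lambda^{-2}$, and halves the bound on the potential. The process stops, because a free parameter is nonzero. When it stops, the marked point has $z=0$ and $r_0<r\le1/2$, and the potential is bounded by $\eta_i$. So we can apply Lemma~\ref{off} to the resulting sequence.

Undoing the dilations, we see that at the point $x_i$ the metric $\omega_{\zeta_i}+dd^cu_i$ is $o(1)$-close to $g_i^*\omega_{\zeta_i}$, where $g_i$ is the product of the elements $e^P$ which were used. The sum of the norms $|P|$ is at most $2C_0\eta_i$, so $g_i\to1$. By the polar decomposition and \eqref{flavour} we have $g_i^*\omega_{\zeta_i}=\omega_{\zeta_i}+dd^cb_{P_i}$ with $P_i\to0$. This formula commutes with dilations. So we may dilate until $r(x_i)=1/2$ and apply Lemma~\ref{off} once more. It gives $|dd^cb_{P_i}|(x_i)\to0$, and the Theorem is proved.\qed

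\section{Local models of Ricci-flat metrics}

Let $X$ be a projective irreducible holomorphic symplectic manifold of dimension $m$. Let $L$ be a nef and big line bundle on $X$, put $\kappa_0=c_1(L)$, and let $\pi:X\to\bX$ be the corresponding contraction onto a normal projective variety. Let $\omega_\infty$ be the singular Ricci-flat metric on $\bX$ in the class $\kappa_0$ (see \cite{EGZ}). On the smooth locus it is a limit of hyperk\"ahler metrics \cite{To}, and we scale the symplectic form $\sigma_0$ so that $(\omega_\infty,\sigma_0)$ is a hyperk\"ahler structure there.

Let $\CX\to(S,0)$ be the Kuranishi family of the pair $(X,\sigma_0)$, with fibres $(X_s,\sigma_s)$. The contraction extends to $\Pi:\CX\to\overline\CX$ over $S$, and $R^q\Pi_*\CO=0$ for $q>0$ (see \cite[11.4]{KM}). Let $T$ be the set of pairs $(s,\kappa)\in S\times H^2(X,\R)$ such that
\begin{itemize}
\item $\kappa$ is a K\"ahler class on $X_s$, and its Ricci-flat metric $\omega_{s,\kappa}$ forms a hyperk\"ahler structure with $\sigma_s$ (this only fixes the scale of $\sigma_s$);
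\item $\kappa$ is nonnegative on the curves in $X$ contracted by $\pi$.
\end{itemize}
The set $T$ contains all K\"ahler classes on $X$ near $\kappa_0$, and all small polarized smoothings of $\bX$. For the second condition see Remark~\ref{nef}.

Let $x\in\bX$ and $F=\pi^{-1}(x)$. We say that $\pi$ is \emph{of quiver type} at $x$ if the germ of $X$ along $F$ is isomorphic to the germ along the core of some $\FM_{(0,\theta)}$ with $(0,\theta)$ free, in such a way that all classes in $H^2(X,\R)$ restrict to tautological classes.

\begin{theorem}\label{main}
Assume that $\pi$ is of quiver type at every point, and let $F$ be a fibre of $\pi$. Then there are a reduced datum, a free parameter $(0,\theta)$, a linear map $j:H^2(X,\R)\to Z$, and a fibrewise symplectic isomorphism $\Theta$ from a neighbourhood of $F$ in $\CX$ to a neighbourhood of the core in the pullback of $\CM_\theta$ under $s\mapsto j[\sigma_s]$, with the following property.

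For every $\eps>0$ there is a neighbourhood $\CU$ of $F$ in $\CX$ such that, for all $(s,\kappa)\in T$ sufficiently close to $(0,\kappa_0)$, the parameter $\zeta=(j[\sigma_s],j\kappa)$ is free, $\FM_\zeta$ is the fibre of $\CM_\theta$ over $\zeta_\C$, and
$$
(1-\eps)\,\Theta^*\omega_\zeta\le\omega_{s,\kappa}\le(1+\eps)\,\Theta^*\omega_\zeta\qquad\text{on }\CU\cap X_s .
$$
\end{theorem}

\begin{theorem}\label{k3}
If $X$ is of $K3^{[n]}$-type, then $\pi$ is of quiver type at every point. So Theorem~\ref{main} applies to every nef and big line bundle on $X$.
\end{theorem}

\subsection*{Deformations near a fibre}

The next Lemma is an analytic form of the local Torelli theorems of \cite{KV,Nm}. Cohomology of $F$ with coefficients in a sheaf means the limit over the neighbourhoods of $F$. Since $H^q(F,\CO)=0$ for $q>0$, we have $H^1(F,\C)=0$ and
\begin{equation}\label{per}
\HH^2(F,\Omega^{\ge1}_{\CX/S})=H^2(F,\C)\otimes\CO_{S,0}.
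\end{equation}
The class of the relative symplectic form in this group is its \emph{local period}.

\begin{lemma}\label{family}
Let $\CX'\to\overline\CX{}'\to S$ be another germ of a family of projective symplectic resolutions. If a symplectic isomorphism of the central fibres near $F$ identifies the local periods, then it extends to a fibrewise symplectic isomorphism $\CX\cong\CX'$ near $F$. The same holds over any smooth subgerm of $S$.
\end{lemma}

\begin{proof}
The obstruction to extending a symplectic isomorphism from one infinitesimal neighbourhood of $0\in S$ to the next one is the difference of the local periods (see \cite{KV}). So we have compatible isomorphisms to all orders.

By the exponential sequence, line bundles near $F$ on both families, and on their infinitesimal versions, are classified by $H^2(F,\mathbb Z)$. Take sufficiently relatively ample bundles $A$ and $A'$ on the two families with the same class. We get an isomorphism of the completed local rings of $\overline\CX$ and $\overline\CX{}'$ over $S$, together with an isomorphism of the completed direct images of $A$ and $A'$. Such a pair, with a prescribed restriction to $s=0$, is a solution of a system of analytic equations. By Artin's theorem \cite{Ar} there is a convergent solution. Each family is the blowup of the direct image of its line bundle. So we get an isomorphism $\CX\cong\CX'$ near $F$ which extends the given one.

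By \eqref{per} the two relative symplectic forms now differ by the differential of a holomorphic relative $1$-form. This form is closed on the central fibre, hence exact there. Subtracting an exact form, we may assume that it vanishes on the central fibre. Then Moser's vector field also vanishes there, so its flow exists near $F$ up to time $1$. It identifies the two forms.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{k3}]
We reduce to moduli spaces by a deformation, as Bakker and Lehn do in \cite{BL}. Consider the subgerm of $S$ on which $L$ and the classes of contracted curves remain Hodge classes. The curves in $F$ span $H_2(F,\R)$, so the local period vanishes on this subgerm. By Lemma~\ref{family} the family over it is trivial near $F$. The points with rational period plane are dense in this subgerm. So we may assume that $X$ has maximal Picard number.

Then the algebraic Mukai lattice of $X$ is isotropic, and $X$ is birational to a moduli space of twisted sheaves on a K3 surface \cite[Proposition~4.1]{Hu}. By \cite[Theorem~1.2]{BM}, $X$ is a moduli space of Bridgeland stable objects, and $L$ comes from a stability condition $\varsigma_0$ in the closure of the corresponding chamber. Thus $\pi$ is the Stein factorization of the map to the moduli space of $\varsigma_0$-semistable objects.

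Near a polystable object, the stack of $\varsigma_0$-semistable objects is analytically isomorphic to $\mu_\C^{-1}(0)/\prod GL(\alpha_j)$ for the Ext-quiver. Under this isomorphism the stable objects for a general nearby stability condition correspond to the $\theta$-stable points, for some free $(0,\theta)$ (see \cite{AS1,AS2} and \cite[\S4]{HL}). This gives the isomorphism of germs. Finally, $H^2(X,\R)$ is spanned by K\"unneth components of the Chern character of the universal object. They extend to the stack, which locally retracts to the classifying space of $\prod GL(\alpha_j)$. So their restrictions to $F$ are tautological.
\end{proof}

\subsection*{The singular metric}

\begin{lemma}\label{cone}
Let $\pi$ be of quiver type at $x$. Then the datum can be chosen reduced, and the isomorphism $\psi$ from the germ of $\FM_{(0,\theta)}$ to the germ of $X$ can be chosen symplectic and such that for small $t$
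\begin{equation}\label{tangent}
\psi^*\omega_\infty=dd^cW_t\ \text{ on }Y^\circ(t),\qquad\sup_{Y^\circ(t)}|W_t-r^2|=o(t^2).
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{red} we may take the datum reduced. Then $\psi$ descends to an isomorphism $(Y,0)\cong(\bX,x)$. We will modify it by flows of holomorphic vector fields on $Y$ which fix $0$. Such a field lifts to the resolution, because $\sigma$ turns it into a $1$-form on $Y^\circ$, and such forms extend \cite{KS}. The lifted flow acts trivially on the cohomology of the core.

A general deformation of $(X,L)$ is a polarized smoothing of $\bX$. Hence $(\bX,\omega_\infty)$ is a non-collapsed limit of polarized Ricci-flat manifolds (see \cite{RZ,DS1}, and also \cite{NO}). The cone $Y$ carries the Ricci-flat cone metric $\omega_0=dd^cr^2$, so it is K-polystable. By \cite{DS2,LX,LWX}, the metric tangent cone of $\bX$ at $x$ is therefore $(Y,\omega_0)$. In particular it is isomorphic to the germ of $\bX$. In this situation \cite[Theorem~1.1]{CS} says that \eqref{tangent} holds for some isomorphism $(Y,0)\to(\bX,x)$. Write it as $\psi\tau$, where $\tau$ is an automorphism of $(Y,0)$.

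The degree valuation of $Y$ is, up to scale, the only divisorial minimizer of the normalized volume \cite{LX}. So $\tau$ preserves it, and $D_t^{-1}\tau D_t$ converges to a graded automorphism $\tau_0$ as $t\to0$. Thus $\psi\tau_0$ satisfies \eqref{tangent}. Two Ricci-flat cone metrics on $Y$ with the same Reeb field differ by an element of the identity component of the group of graded automorphisms \cite[Appendix]{DS2}. So $\tau_0=\tau_1\iota$, where $\tau_1$ lies in this component and $\iota$ is an isometry. We replace $\psi$ by $\psi\tau_1$, which satisfies \eqref{tangent}.

It remains to make $\psi$ symplectic. The volume form of $\psi^*\omega_\infty$ is $|f|^2\omega_0^m$ for a holomorphic unit $f$, and \eqref{tangent} forces $|f(0)|=1$. By Savin's theorem, $t^{-2}D_t^*\psi^*\omega_\infty\to\omega_0$ smoothly on $Y^\circ$. Hence the forms $t^{-2}D_t^*\psi^*\sigma_0$ are locally bounded. They converge to the component $\sigma'$ of $\psi^*\sigma_0$ of weight $2$, and $(\omega_0,\sigma')$ is a hyperk\"ahler structure.

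So $\sigma'=\sigma(U\cdot,\cdot)$ for a parallel unitary endomorphism $U$. Write $U=e^a$, where $a$ is a skew-hermitian polynomial in $U$. The vector field $\frac12aE$ is holomorphic and Killing, it preserves $r$, and its time one flow pulls $\sigma$ back to $\sigma'$. Thus we may assume that $\sigma'=\sigma$. Then $\psi^*\sigma_0-\sigma$ is the differential of a $1$-form with weights at least $3$. The corresponding Moser vector field has positive weights. Its flow $\tau_2$ makes $\psi$ symplectic, and it preserves \eqref{tangent} because $D_t^{-1}\tau_2D_t\to1$.
\end{proof}

Let $j$ be the restriction to $F$ followed by a right inverse of $\cl$. Then $\CX$ and the pullback of $\CM_\theta$ have the same local periods, and Lemma~\ref{family} extends $\psi^{-1}$ to an isomorphism $\Theta$. We omit $\Theta$ from the notation.

From now on we fix a sequence $(s_i,\kappa_i)\to(0,\kappa_0)$ in $T$ and put
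$$
X_i=X_{s_i},\qquad\omega_i=\omega_{s_i,\kappa_i},\qquad\zeta_i=(j[\sigma_{s_i}],j\kappa_i).
$$
Note that $\zeta_i\to0$.

\begin{lemma}\label{free}
For large $i$ the parameter $\zeta_i$ is free, $\FM_{\zeta_i}$ is a fibre of $\CM_\theta$, and $\zeta_{\R,i}\in\mathbf C_\theta$.
\end{lemma}

\begin{proof}
Consider the segment from $(\zeta_{\C,i},\theta/i)$ to $\zeta_i$. The stable locus does not change as long as the parameter is free. Suppose that $(\zeta_{\C,i},\xi_i)$ is the first point of the segment which is not free. By Lemmas~\ref{adm}$(i)$ and~\ref{red}$(ii)$, the fibre of $\CM_\theta$ is a resolution of a variety with singular points near $0$. So it contains a compact curve near the core on which $\cl(\xi_i)$ has degree zero. This is impossible, because both $\cl(\theta)$ and the K\"ahler class $\kappa_i$ are positive on this curve.

The same argument applies to the segment from $(0,\theta/i)$ to $(0,\zeta_{\R,i})$ without its last point, since $\kappa_i$ is nonnegative on the contracted curves. This gives the last statement.
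\end{proof}

\subsection*{Convergence of potentials}

We identify all $X_s$ with $X$ as smooth manifolds. We need a version of the $dd^c$-lemma with estimates.

\begin{lemma}\label{ddc}
Let $\vartheta_i$ be exact real $(1,1)$-forms on the intersections of $X_i$ with a fixed neighbourhood of $F$. If $\vartheta_i\to0$ smoothly, then on a smaller fixed neighbourhood $\vartheta_i=dd^cy_i$ with $y_i\to0$ uniformly.
\end{lemma}

\begin{proof}
Let $t_1,\dots,t_l$ be coordinates on $S$. Let $\CN_k$ be the sheaf on $F$ whose germs are sequences, taken modulo finitely many terms, of holomorphic functions on the intersections of a fixed open set with the submanifolds $\{t_a=t_a(s_i),\ a\le k\}$, which tend to zero locally uniformly. Multiplication by $t_{k+1}-t_{k+1}(s_i)$ gives exact sequences
$$
0\to\CN_k\to\CN_k\to\CN_{k+1}\to0 .
$$
The \v Cech complex of $\CO$ for a Stein cover of the preimage of a Stein neighbourhood of $x$ in $\overline\CX$ is a complex of Fr\'echet spaces, exact in positive degrees. A sequence tending to zero lifts along a surjection of Fr\'echet spaces to such a sequence. So $H^q(F,\CN_0)=0$ for $q>0$, and by induction $H^1(F,\CN_l)=0$.

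By the same lifting property, $\vartheta_i=da_i$ for real forms $a_i\to0$. The local $\bar\partial$-primitives of $a_i^{0,1}$ can be chosen tending to zero, and they define a class in $H^1(F,\CN_l)$. Hence $a_i^{0,1}=\bar\partial f_i$ with $f_i\to0$, and we take for $y_i$ a constant multiple of the imaginary part of $f_i$.
\end{proof}

Let $\chi$ be a K\"ahler form on $\bX$ whose pullback represents $\kappa_0$, and write $\omega_\infty=\chi+dd^c\varphi_\infty$. Choose closed real $(1,1)$-forms $\chi_i\in\kappa_i$ on $X_i$ which converge smoothly to $\pi^*\chi$. They need not be positive. Write $\omega_i=\chi_i+dd^c\varphi_i$. We normalize all potentials to have mean zero.

\begin{proposition}\label{conv}
We have $\varphi_i\to\varphi_\infty\circ\pi$ uniformly.
\end{proposition}

\begin{proof}
Let $\varphi'$ be any smooth function on $\bX$ such that $\chi+dd^c\varphi'$ is K\"ahler. We first show that there are continuous $\chi_i$-plurisubharmonic functions $\psi_i$ which converge uniformly to $\varphi'\circ\pi$.

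Put $\chi_i'=\chi_i+dd^c(\varphi'\circ\pi)$. Near any point of $\bX$, extend a local potential of $\chi+dd^c\varphi'$ to a smooth strictly plurisubharmonic function $q$ on $\overline\CX$. In the quiver chart at this point, Lemma~\ref{ddc} gives
\begin{equation}\label{local}
\gamma_{\zeta_{\R,i}}+dd^cq=\chi_i'+dd^cy_i,\qquad y_i\to0 .
\end{equation}
Choose finitely many such charts, and in each of them a cutoff function $0\le c\le1$ on $\overline\CX$, so that the interiors of the sets $\{c=1\}$ cover $\bX$. Let $\delta'$ be so small that all $q+\delta'c$ are plurisubharmonic. For any $\delta>0$ the form $\gamma_{\zeta_{\R,i}}+\delta\,dd^c\rho_{\zeta_{\R,i}/\delta}$ is a positive multiple of a Nakajima metric. So the functions
$$
y_i+\delta\rho_{\zeta_{\R,i}/\delta}+\delta'c
$$
are $\chi_i'$-plurisubharmonic. By Lemmas~\ref{rho} and~\ref{free} they converge uniformly to $\delta\bar r^2+\delta'c$. If $\delta$ is much smaller than $\delta'$ and $i$ is large, their maximum over the charts is a continuous $\chi_i'$-plurisubharmonic function on $X_i$, bounded by $2\delta'$. Adding $\varphi'\circ\pi$ and letting $\delta'\to0$ slowly, we get $\psi_i$.

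The volume forms $\omega_i^m$ are determined by $\sigma_{s_i}$, so they converge smoothly to a positive form. The classes $\kappa_i$ are bounded. These two facts bound the diameter of $\omega_i$, by the proof of \cite[Theorem~3.1]{To}. Hence the heat kernel of $\omega_i$ is at most $Ct^{-m}$ for $t\le1$. Since $\Delta_{\omega_i}(\psi_i-\varphi_i)\ge-C$, we get
\begin{equation}\label{heat}
\sup(\psi_i-\varphi_i)\le Ct^{-m}\|(\psi_i-\varphi_i)_+\|_{L^1}+Ct,\qquad0<t\le1 .
\end{equation}

By the compactness of quasi-plurisubharmonic functions we may assume that $\varphi_i\to\varphi$ in $L^1$. Applying \eqref{heat} with $\varphi'=0$ we see that $\varphi$ is bounded. The $m$-th root of the determinant is an infimum of linear functions, so in the limit we get $(\pi^*\chi+dd^c\varphi)^m\ge\pi^*\omega_\infty^m$. Both sides have the same total mass, so they are equal. By uniqueness \cite{EGZ} we have $\varphi=\varphi_\infty\circ\pi$.

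The function $\varphi_\infty$ is continuous, and it is a uniform limit of functions $\varphi'$ as above (see \cite{EGZ,CGZ}). Hartogs' lemma gives $\limsup\sup(\varphi_i-\varphi)\le0$. For the opposite bound take $\varphi'\le\varphi_\infty$ close to $\varphi_\infty$. Then the $L^1$-norm in \eqref{heat} tends to zero, so $\limsup\sup(\psi_i-\varphi_i)\le0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Given $\eps$, take $\eta$ from Theorem~\ref{stab}. By \eqref{tangent} we can fix $t$ so small that $|W_t-r^2|\le\eta t^2/30$. We put $\CU=\{\bar r<t/7\}$. It suffices to prove the statement along an arbitrary sequence $(s_i,\kappa_i)$ as above, for large $i$. Note that the neighbourhood in Lemma~\ref{ddc} can be chosen independently of the sequence, since its proof shrinks a fixed cover finitely many times. So $t$ does not depend on the sequence.

The statements about $\zeta_i$ are Lemma~\ref{free}. By \eqref{local} with $\varphi'=0$, near $F$ we have
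$$
\omega_i=\omega_{\zeta_i}+dd^cu_i,\qquad u_i=\varphi_i+q-y_i-\rho_{\zeta_{\R,i}} .
$$
By Proposition~\ref{conv} and Lemma~\ref{rho}, the $u_i$ converge uniformly to $\varphi_\infty+q-\bar r^2$.

The function $\varphi_\infty+q-W_t$ is bounded and pluriharmonic on $Y^\circ(t)$. It extends to the resolution, which has no first cohomology. So it is the real part of a holomorphic function on $Y(t)$. Approximate this function on $Y(t/2)$, within $\eta t^2/30$, by an invariant polynomial $f$. Then for large $i$ we have
$$
|u_i-\Re f|\le\eta\,(t/3)^2\qquad\text{on }\FM_{\zeta_i}(t/3).
$$
Since $\Theta$ is symplectic, $u_i-\Re f$ is a hyperk\"ahler potential. After a dilation, Theorem~\ref{stab} gives $|dd^cu_i|\le\eps$ on $\FM_{\zeta_i}(t/6)$. By the remark after \eqref{proper}, this set contains $\CU\cap X_i$ for large $i$.
\end{proof}

\begin{remark}\label{nef}
For $K3^{[n]}$-type, the second condition in the definition of $T$ is no loss of generality. Let $(X_i,\sigma_i,\kappa_i)$ be any marked hyperk\"ahler manifolds in the component of $X$, with periods tending to $([\sigma_0],\kappa_0)$. We use the description of K\"ahler cones by walls and the Torelli theorem (see \cite{AV,Mk}). Only the finitely many walls orthogonal to $[\sigma_0]$ and $\kappa_0$ matter for nearby periods. Along a subsequence, the $\kappa_i$ lie in the closure of one chamber of these walls in $H^2(X,\R)$. Near $\kappa_0$ this chamber cuts out the K\"ahler cone of a marked manifold $X'$ with the same period as $X$, on which $\kappa_0$ is nef and big. Then $X_i$ is a small deformation of $X'$, and the pairs $(s_i,\kappa_i)$ lie in the set $T$ formed for $X'$.
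\end{remark}

\section{Geometric applications}

We keep the assumptions of Theorem~\ref{main} and a sequence $(s_i,\kappa_i)\to(0,\kappa_0)$ in $T$. A \emph{bubble} of this sequence is a pointed Gromov--Hausdorff limit of a subsequence of $(X_i,R_i^2\omega_i,x_i)$, where $x_i\in X_i$ and $R_i\to\infty$. We regard a singular quiver variety as the metric completion of its open stratum.

\begin{theorem}\label{bubble}
Every bubble is isometric to a quiver variety with Nakajima's metric. Its datum is an iterated slice of the datum attached to the fibre $F$ which the points $x_i$ approach, and its parameter is the limit of the restrictions of $R_i^2\zeta_i$. In particular, if $R_ir(x_i)$ is bounded and $R_i^2\zeta_i\to\zeta$, then the bubble is $\FM_\zeta$.
\end{theorem}

\begin{proof}
By Theorem~\ref{main} we may replace $(X_i,R_i^2\omega_i)$ by $\FM_{R_i^2\zeta_i}$. So we have to find the limit of a sequence $(\FM_{\zeta_i'},y_i)$ with free parameters. After a translation we may assume that $y_i$ has $z=0$.

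If $r(y_i)\to\infty$, we dilate so that $r(y_i)=1$. Then $y_i$ tends to a point outside $\BM^K$. By Lemma~\ref{slice} and Theorem~\ref{stab}, the slice charts are $(1+\eps)$-bi-Lipschitz near this point. So we may replace the datum by the slice, and use induction on $\dim K$.

If $r(y_i)$ is bounded, we may assume that $\zeta_i'\to\zeta$. By Lemma~\ref{adm}, the limit $V$ is non-collapsed and contains $\FM_\zeta^\circ$ as a dense open subset, embedded by a local isometry. The regular part of $V$ is a connected K\"ahler manifold with metric completion $V$ (see \cite{CC,CN}). The maps to $\BM\git G$ converge to a holomorphic map on this manifold. The complement of $\FM_\zeta^\circ$ in it lies in the preimage of a subvariety of dimension less than $m$, hence in a proper analytic subset. Removing such a subset does not change distances. So $V$ is the completion of $\FM_\zeta^\circ$.
\end{proof}

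\begin{corollary}
Suppose that the curvature of $\omega_i$ is unbounded. Then there are a fibre $F$ and a dimension vector $0<\beta<\alpha$ for its datum such that, along a subsequence,
$$
\max|\mathrm{Rm}(\omega_i)|\cdot|\zeta_i\cdot\beta|
$$
tends to a finite positive limit.
\end{corollary}

\begin{proof}
Let $R_i^2$ be the maximum of the curvature and let $x_i$ be a point where it is attained. The bubble is smooth and not flat, so it is not a cone, and its parameter is nonzero. The coordinates of this parameter are limits of $R_i^2\,\zeta_i\cdot\beta$, where $\beta$ runs over the dimension vectors corresponding to the vertices of the iterated slice.
\end{proof}

Finally, let us return to the varieties of \cite{Ku}. Let $\overline A$ be a projective K3 surface with a singular point $a$ of type $\C^2/\Gamma$, and let $A$ be its minimal resolution. Take $X=A^{[n]}$ with $n\ge2$, $\bX=S^n\overline A$ and $x=n\cdot a$. A $\Gamma$-equivariant Darboux chart which is unitary at $a$ gives an isomorphism $\psi$ as in Lemma~\ref{cone}. Here $\FM_{(0,\theta)}=X_\Gamma^{[n]}$ by \cite{Ku}, and all classes are tautological by \cite{MN}.

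For a K\"ahler class $\kappa$ on $X$, the Ricci-flat metrics in the classes $\kappa_0+t\kappa$, multiplied by $t^{-1}$, converge near $F$ as $t\to0$ to Nakajima's metric on $X_\Gamma^{[n]}$ with parameter $(0,j\kappa)$. If instead we smooth $\bX$ and keep the polarization, the parameter is $(j[\sigma_s],0)$, and the models are the generalized Calogero--Moser spaces. The contractions of general moduli spaces of sheaves lead to Ext-quivers of wild type, whose cones need not be quotient singularities. The same theorems apply to all of them.

\end{document}
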